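\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\newtheorem*{thma}{Theorem A}
\newtheorem*{cora}{Corollary A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{que}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Cost}{Cost}

\begin{document}

\title{Prescribing Dehn functions of subgroups of a right-angled Artin group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a single right-angled Artin group in which every quickly computable function $f$, with $f(n)/n^2$ non-decreasing, occurs as the Dehn function of a finitely presented subgroup. This gives Dehn functions $n^\alpha$ for a dense set of $\alpha\in[2,\infty)$, Dehn functions of intermediate growth, and Dehn functions above any given recursive function. We also show that not every recursive Dehn function occurs inside a right-angled Artin group.
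\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Right-angled Artin groups (RAAGs) have linear or quadratic Dehn functions, but their finitely presented subgroups can have larger ones. Bridson~\cite{Bri} found a subgroup with exponential Dehn function. Brady and Soroko~\cite{BS} realized $n^k$ for each positive integer $k$, in a RAAG depending on $k$. Llosa Isenrich and Tessera~\cite{LT} obtained polynomial lower bounds of arbitrary degree inside products of free groups. Chang, Garc\'ia-Mej\'ia and Migliorini~\cite{CGM} determined the Dehn functions of all finitely presented Bestvina--Brady groups; these are polynomials of degree at most four. To our knowledge, $n^k$ and $e^n$ are the only functions that have been realized so far.

This leaves two questions. The first is Question~2 of~\cite{BS}, which asks whether a subgroup of a RAAG can have a Dehn function faster than exponential, or one that is slower than exponential without being polynomial. The second asks for which real $\alpha$ the function $n^\alpha$ occurs.

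Much more is known in larger classes of groups. Among all finitely presented groups the exponents are dense in $[2,\infty)$~\cite{BrBr}, and they include every $\alpha\ge2$ computable in doubly exponential time~\cite{SBR,Ols}. Subgroups of CAT(0) groups realize a dense set of exponents~\cite{BF}, as well as iterated exponentials~\cite{BT}. Dani and Riley~\cite{DR} recently realized a wide range of \emph{distortion} functions in virtually special hyperbolic groups.

We show that one RAAG contains subgroups with all these kinds of Dehn function. Logarithms are to the base $2$.

\begin{defi}
A function $f\colon\{1,2,\dots\}\to[1,\infty)$ is \emph{admissible} if $f(n)/n^2$ is non-decreasing and there is an integer-valued function $\varphi(m)=\log f(2^m)+O(1)$ such that the relation $\varphi(m)\le b$ is decidable in polynomial time, the integers $m,b\ge0$ being written in binary.
\end{defi}

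\begin{thma}
There is a right-angled Artin group $A$ such that, for every admissible $f$, the group $A$ contains a finitely presented subgroup with Dehn function $\simeq f$. This subgroup has a finite classifying space.
\end{thma}

\begin{cora}
The Dehn functions of finitely presented subgroups of $A$ include:
\begin{enumerate}
\item $n^\alpha$ for each real $\alpha\ge2$ whose digits are computable in polynomial time, for instance each algebraic $\alpha\ge2$;
\item $n^2\log\log n$, $n^\alpha(\log n)^\beta$, $n^{\log n}$ and $\exp(n^\gamma)$, for rational $\alpha\ge2$, $\beta\ge0$, $\gamma>0$, and all iterated exponentials;
\item for each recursive function $h$, a function $\succeq h$.
\end{enumerate}
The same holds in some group $SL(d,\Z)$ and in some mapping class group.
\end{cora}

So both parts of the question of Brady and Soroko have a positive answer. A subquadratic Dehn function is linear~\cite{Bow}, so the set of exponents $\alpha\ge1$ occurring in $A$ has closure exactly $\{1\}\cup[2,\infty)$. Part (3) is also best possible, since subgroups of RAAGs have solvable word problem and hence recursive Dehn functions.

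One might hope that \emph{every} recursive Dehn function occurs in a RAAG. Our second result shows that this is false, and that the complexity hypothesis in Theorem~A cannot be weakened to recursiveness.

\begin{thmb}
There is a recursive function $f$, with $f(n)/n^2$ non-decreasing, which is equivalent to the Dehn function of a finitely presented group but not to that of any finitely presented subgroup of a RAAG.
\end{thmb}

The two theorems do not give an exact characterization; see section~\ref{sec:open}.

Our groups have the hub-and-sector form of the $S$-machine groups of Sapir, Birget and Rips~\cite{SBR}, with commutative tapes. Counter machines that halt from every configuration were used by Kharlampovich, Myasnikov and Sapir~\cite{KMS} to build residually finite solvable groups with large Dehn functions. Here a similar halting condition yields an embedding in a RAAG. The embedding uses a cube complex modelled on those of Bestvina--Brady theory~\cite{BB,DL} and on state complexes~\cite{GP}, with the local isometry principle of~\cite{HW}.

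\medskip
Section~\ref{sec:prelim} contains preliminaries on Dehn functions and counter machines. In section~\ref{sec:groups} we attach a group $G_M$ to a machine $M$. When the configuration graph of $M$ is a tree, we embed $G_M$ in a RAAG depending only on the number of counters (Proposition~\ref{prop:embed}), and we let it act on a negatively curved complex of octagons.

In section~\ref{sec:dehn} we bound the Dehn function of $G_M$ on both sides by the cost of running $M$ (Propositions~\ref{prop:lower} and~\ref{prop:upper}). The main theorems are proved in section~\ref{sec:main}. They rely on a machine with ten counters and prescribed cost, whose construction is postponed to section~\ref{sec:machine}. Section~\ref{sec:open} contains two questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dehn functions}
We write $g\preceq h$ if $g(n)\le Ch(Cn+C)+Cn+C$ for some $C$, and $g\simeq h$ if $g\preceq h\preceq g$. We write $g\lesssim h$ if $g\le Ch$. The letter $C$ denotes positive integer constants, which may change from line to line and may depend on the machine and on $f$.

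The \emph{area} of a null-homotopic edge loop in a $2$--complex $K$ is the least number of $2$--cells in a van Kampen diagram for it. The Dehn function $\delta_K(n)$ is the largest area of such a loop of length at most $n$. For finite connected $K$ it is $\simeq$ equivalent to the Dehn function of $\pi_1K$. Geodesics are taken in the $1$--skeleton, with edges of length one.

Throughout, $f$ is a function with $f(1)\ge1$ and $f(n)/n^2$ non-decreasing. Thus
\[
f(n)\ge n^2,\qquad f(m)+f(n)\le f(m+n),\qquad m^2f(n)\le f(mn).
\]
In particular, $g\preceq f$ if and only if $g(n)\le f(Cn)$ for some $C$ and all $n\ge1$.

The following subdivision argument goes back to Gromov; compare~\cite{CF}.

\begin{lem}\label{lem:dyadic}
Let $X$ be a simply connected $2$--complex whose edges have distinct endpoints. If every geodesic triangle of perimeter at most $n$ has area at most $f(Cn)$, then $\delta_X\preceq f$.
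\end{lem}
\begin{proof}
Pad a given loop with constant edges so that its length $n$ is a power of $2$. Join the ends of each dyadic arc by a geodesic, using the arc itself if it has length one. This divides the loop into triangles. For each $0\le i<\log n$ there are $2^i$ of them, of perimeter at most $2n/2^i$. The total area is at most $\sum_i2^if(2Cn/2^i)\le2f(2Cn)$.
\end{proof}

\subsection{Counter machines}
Let $\varepsilon_1,\dots,\varepsilon_k$ be the standard basis of $\Z^k$, and let $|s|$ be the $\ell_1$-norm of $s\in\Z^k$.

\begin{defi}(Machine)
A \emph{machine} with $k$ counters is a finite oriented graph $M$ in which each edge $\theta$ carries a \emph{test} $J(\theta)\subset\{1,\dots,k\}$ and a \emph{shift} $v(\theta)\in\Z^k$. The vertices of $M$ are called \emph{states}. Put
\[
U_\theta=\{s\in\Z^k\mid s_j=0\text{ for all }j\in J(\theta)\}.
\]
A \emph{configuration} is a pair $c=(q,s)$, where $q$ is a state and $s\in\Z^k$. Its \emph{size} is $|c|=|s|$. The \emph{configuration graph} $\cC$ has the configurations as vertices. For each edge $\theta$ from $q$ to $q'$ and each $s\in U_\theta$, it has an edge from $(q,s)$ to $(q',s+v(\theta))$, with label $\theta$ and \emph{weight} $1+|s|$.
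\end{defi}

Note that counters may be negative and that paths may cross edges of $\cC$ in either direction.

\begin{defi}(Cost)
A machine with a base state $q_0$ is \emph{arboreal} if $\cC$ is a tree. In this case $\cost(c)$ is the total weight of the geodesic from $c$ to the root $c_0=(q_0,0)$, and
\[
\Cost_M(n)=\max\{\cost(c)\mid |c|\le n\}.
\]
\end{defi}

\section{Groups $G_M$}\label{sec:groups}

In this section and the next, $M$ is an arboreal machine with $k$ counters.

\subsection{Definition}
Let $S$ be the following $2$--complex. Its vertices are the states. It has loops $a_1,\dots,a_k$ at every state, and two edges $\theta,\theta'$ from $q$ to $q'$ for every edge $\theta$ of $M$ from $q$ to $q'$. Write $a^s=a_1^{s_1}\cdots a_k^{s_k}$. The $2$--cells correspond to the relations
\[
a_ja_l=a_la_j\ \ (j<l,\text{ at every state}),\qquad
a_j\theta=\theta a_j\ \ (j\notin J(\theta)),\qquad
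\theta'=\theta a^{v(\theta)}.
\]

Take eight copies $S_i$ of $S$, indexed by $i\in\Z/8$. For each $i$ and each state $q$, add an edge $r_i$, called a \emph{rung}, from $q\in S_i$ to $q\in S_{i+1}$. For each $i$ and $\theta$, add a square for the relation
\[
\theta_i'\,r_i=r_i\,\theta_{i+1},
\]
where subscripts indicate the copy of $S$. The result is a graph of spaces $K_0$ over a cycle of length eight, with edge spaces $M$. Let $K$ be obtained by attaching one more $2$--cell, the \emph{hub}, along the loop $r_0r_1\cdots r_7$ at the state $q_0$. We define
\[
G_M=\pi_1K.
\]
Collapsing the loops $a_j$ and the rungs, and sending both $\theta_i$ and $\theta_i'$ to $\theta$, defines a map $K\to M$. It is an isomorphism on each of the copies of $M$ formed by the edges $\theta_i$ or by the edges $\theta_i'$.

\subsection{Embedding in a RAAG}
Let $A_k$ be the RAAG with generators $e_{i,j}$ ($i\in\Z/8$, $1\le j\le k$) and $x_J,y_J$ ($J\subset\{1,\dots,k\}$), and relations
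\[
[e_{i,j},e_{i',j'}]=1\ \text{ if } i-i'\in\{0,\pm1\},\qquad
[x_J,e_{i,j}]=[y_J,e_{i,j}]=1\ \text{ if } j\notin J.
\]

\begin{prop}\label{prop:embed}
The group $G_M$ embeds in $A_k$, and each $\pi_1S_i\to G_M$ is injective.
\end{prop}
\begin{proof}
Let $A(M)$ be the RAAG defined like $A_k$, but with $x_J,y_J$ replaced by the edges $\theta$ of $M$ that have $J(\theta)=J$. Both groups are graph products over the same graph, and every free group of finite rank embeds in $\langle x_J,y_J\rangle$. By the normal form theorem for graph products~\cite{Gre}, $A(M)$ embeds in $A_k$.

Enlarge $\cC$ by adding an edge labelled $e_{i,j}$ from $(q,s)$ to $(q,s+\varepsilon_j)$, for all $q,s,i,j$. At each vertex there is at most one incoming and at most one outgoing edge with a given label. Since $U_\theta$ is invariant under $\varepsilon_j$ for $j\notin J(\theta)$, edges at a vertex with distinct, pairwise commuting labels span the $1$--skeleton of a cube. Fill in all these cubes and call the resulting complex $Y$. Let $W_i\subset Y$ be the subcomplex that uses only the labels $\theta$ and $e_{i,*}$. Let $Y_i$ be the one that uses only $\theta$, $e_{i,*}$ and $e_{i+1,*}$.

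A word which is trivial in $A(M)$ can be reduced to the empty word by cancelling inverse letters and exchanging adjacent commuting letters. If the word labels a path in $Y$ or $Y_i$, each such move is a homotopy in that complex. So reading labels embeds $\pi_1Y$ and $\pi_1Y_i$ in $A(M)$. In particular, $\pi_1Y_i\to\pi_1Y$ is injective.

Write $e_i^s=e_{i,1}^{s_1}\cdots e_{i,k}^{s_k}$. Define $\iota\colon K\to Y$ by collapsing the rungs and the hub, and by setting, on $S_i$,
\[
q\mapsto(q,0),\qquad a_j\mapsto e_{i,j}e_{i+1,j}^{-1},\qquad
\theta\mapsto\theta e_i^{-v(\theta)},\qquad
\theta'\mapsto\theta e_{i+1}^{-v(\theta)}.
\]
The relations of $S_i$ go to loops in $Y_i$ with trivial label, and $\theta'_i,\theta_{i+1}$ have the same image. So $\iota$ extends over the $2$--cells, with $\iota(S_i)\subset Y_i$.

The complex $W_i$ is a graph of Euclidean spaces over $M$. Hence $\theta\mapsto\theta e_i^{-v(\theta)}$ induces an isomorphism $\pi_1M\to\pi_1W_i$. The complex $Y_i$ is a graph of spaces over $M$ whose vertex and edge spaces are covers of tori. Its vertex groups are the kernel of the sum map $\Z^k\times\Z^k\to\Z^k$, with basis $\iota(a_1),\dots,\iota(a_k)$. Its edge group for $\theta$ has basis $\{\iota(a_j)\mid j\notin J(\theta)\}$ at both ends. The complex $S_i$ has the same graph of groups, so $\pi_1S_i\to\pi_1Y_i$ is an isomorphism.

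Finally, $\cC$ is a spanning tree of $Y$ contained in every $W_i$. Each remaining edge lies in exactly one $W_i$, and each square lies in some $Y_i$. Therefore $\pi_1Y$ is the quotient of the free product of the groups $\pi_1Y_i$ in which, for each $i$, the images of $\pi_1W_i$ in $\pi_1Y_{i-1}$ and $\pi_1Y_i$ are identified. The group $\pi_1K$ has the same description in terms of $\pi_1S_i$ and $\pi_1M$, because the hub kills the stable letter of $\pi_1K_0$. Thus $\iota_*\colon G_M\to\pi_1Y$ is an isomorphism, and both claims follow.
\end{proof}

\subsection{The universal cover of $S$}
After the edges $\theta'$ are eliminated, $S$ is the $2$--skeleton of a compact non-positively curved cube complex, whose cubes correspond to sets of commuting letters. So $\delta_S(n)\lesssim n^2$.

The components of the union of the $a$-edges of $\wt S$ are called \emph{flats}. They are the vertices of the Bass--Serre tree $\cT$ of $S$ over $M$. The $\theta$-edge and the $\theta'$-edge issuing from a vertex lie over the same edge of $\cT$. The $\theta$-edges issuing from $x$ and $xa^s$ lie over the same edge of $\cT$ if and only if $s\in U_\theta$.

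The components of the union of the unprimed edges $\theta$ are called \emph{left trees}. Those formed by the primed edges are called \emph{right trees}. Each is a copy of $\wt M$, and each maps to $\cT$ by an immersion, hence injectively.

The assignment $a_j\mapsto\varepsilon_j$, $\theta\mapsto0$, $\theta'\mapsto v(\theta)$ respects the relations of $S$. Consequently
\begin{equation}\label{eq:flat}
|s|\lesssim d(x,xa^s).
\end{equation}
For $s\in U_\theta$, each of the relations
\begin{equation}\label{eq:step}
a^s\theta'=\theta a^{s+v(\theta)},\qquad a^s\theta=\theta a^s,\qquad a^s\theta'=\theta'a^s
\end{equation}
has area $\lesssim1+|s|$.

\begin{lem}\label{lem:trees}
Let $\Lambda$ be a left tree and $\Lambda'$ a right tree whose images in $\cT$ have non-empty intersection $I$.
\begin{enumerate}
\item To a flat in $I$, which lies over the state $q$ and meets $\Lambda$ in $x$ and $\Lambda'$ in $xa^s$, assign the configuration $c=(q,s)$. This defines an isomorphism $I\to\cC$. We write $x_c=x$ and $x'_c=xa^s$.
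\item If $\gamma$ is a path of length $\ell$ from $\Lambda$ to $\Lambda'$, there is a configuration $c$ with $|c|\lesssim\ell$ such that the ends of $\gamma$ are joined to $x_c$ and $x_c'$ by paths of length at most $\ell$ in $\Lambda$ and $\Lambda'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The $\theta$-edge leaving $x$ and the $\theta'$-edge leaving $xa^s$ lie over the same edge of $\cT$ exactly when $s\in U_\theta$. In that case the next flat has offset $s+v(\theta)$, by~\eqref{eq:step}. Likewise, the incoming edges lie over the same edge exactly when $s-v(\theta)\in U_\theta$. So $I\to\cC$ is a covering map. It is an isomorphism because $I$ is connected and $\cC$ is a tree.

(2) A path in $\cT$ between two intersecting subtrees meets their intersection. So $\gamma$ visits a flat of $I$; let $c$ be its configuration. The distances in $\cT$ from this flat to the images of the ends of $\gamma$ are at most $\ell$. Since $\Lambda$ and $\Lambda'$ embed in $\cT$, this gives the two paths. Then $d(x_c,x'_c)\le3\ell$, and~\eqref{eq:flat} applies.
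\end{proof}

\subsection{A complex of octagons}
Put $X=\wt K$ and $X_0=\wt{K_0}$. In either space, a \emph{sector} is a component of the preimage of some $S_i$. By Proposition~\ref{prop:embed} it is a copy of $\wt S$. A \emph{wall} is a connected union of rungs and of the squares between them which is maximal with this property. It is a copy of $\wt M\times[0,1]$, joining a right tree in one sector to a left tree in another.

Collapse each sector to a vertex and each wall to an edge. This turns $X_0$ into a tree. It turns $X$ into a $2$--complex $P$ whose faces are embedded octagons, one for each lift of the hub. Thus $G_M$ is the fundamental group of a polygon of groups in the sense of Gersten and Stallings~\cite{Sta}.

\begin{prop}\label{prop:P}
The vertex links of $P$ have girth at least $4$, and $P$ is contractible. The group $G_M$ has a finite classifying space.
\end{prop}
\begin{proof}
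The vertices of the link at a sector are its left and right trees. There is one edge for each lift of $q_0$, joining the left tree and the right tree through that lift. So the link is bipartite. A left and a right tree share at most one lift of $q_0$, because by Lemma~\ref{lem:trees}(1) only one flat corresponds to $c_0$. Hence the girth is at least $4$.

Every edge loop in $P$ is the image of a loop in $X$, so $P$ is simply connected. Metrize its faces as regular right-angled hyperbolic octagons. Then $P$ is CAT$(-1)$ by~\cite[II.5.4, II.5.6]{BH}, and so it is contractible.

Now add the higher-dimensional cubes to each $S_i$. The sectors become contractible, and so do the walls' cross-sections $\wt M$. The universal cover of the enlarged finite complex is therefore homotopy equivalent to $P$.
\end{proof}

\section{Bounding the Dehn function of $G_M$}\label{sec:dehn}

\subsection{The lower bound}
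For a configuration $c=(q,s)$ consider the loop
\[
R_c=a^sr_0\,a^sr_1\cdots a^sr_7
\]
at the state $q$, of length $8|s|+8$. Fix a lift $\Pi$ of the hub. In each of the eight sectors that it meets, apply Lemma~\ref{lem:trees}(1) to the left and right trees through the corner of $\Pi$. The points $x_c,x'_c$ in these sectors lie on a lift of $R_c$, which we call $R_c(\Pi)$. It has the same image in $P$ as $\partial\Pi=R_{c_0}(\Pi)$.

If $c$ and $c'$ are adjacent in $\cC$, then $R_c(\Pi)$ and $R_{c'}(\Pi)$ bound an annulus made of eight wall squares and eight diagrams for the first relation in~\eqref{eq:step}. Following the geodesic from $c_0$ to $c$ gives the \emph{standard filling} of $R_c(\Pi)$. It shows that
\begin{equation}\label{eq:disc}
\Area(R_c)\lesssim1+\cost(c).
\end{equation}

\begin{prop}\label{prop:lower}
We have $\Area(R_c)\ge\cost(c)$. Hence $\Cost_M\preceq\delta_K$.
\end{prop}
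\begin{proof}
Let $\xi$ be the $2$--chain in $X$ of any van Kampen diagram for $R_c(\Pi)$, and let $\xi_0$ be that of the standard filling. Then $\xi-\xi_0$ is a cycle. As $H_2(P)=0$, it involves no hubs. Its part in a wall is then a $1$--cycle in the tree $\wt M$, as one sees from the coefficients of the rungs in its boundary. So this part vanishes too, and $\xi-\xi_0$ is a sum of cycles in sectors.

Fix a sector meeting $\Pi$, and let $\xi'$ be the part of $\xi$ in it. We have shown that $\partial\xi'$ is the boundary of the corresponding part of $\xi_0$. This is the loop formed by the geodesic from $x_{c_0}$ to $x_c$ in the left tree, the path $a^s$, and the geodesic from $x'_c$ to $x'_{c_0}$ in the right tree.

Take an edge of the geodesic $[c_0,c]\subset\cC$, with label $\theta$ and initial vertex $(p,u)$, and let $\epsilon$ be the corresponding edge of $\cT$. Exactly two edges of $\partial\xi'$ lie over $\epsilon$, and they have opposite signs. They are a $\theta$-edge issuing from a vertex $x$ and the $\theta'$-edge issuing from $xa^u$.

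Every $2$--cell containing an edge over $\epsilon$ contains exactly two such edges, with opposite signs. So the support of $\xi'$ contains a sequence of distinct cells leading from the first edge to the second, in which consecutive cells share an edge over $\epsilon$. A commutation cell moves the initial vertex of the edge by one step in its flat. A cell $\theta'=\theta a^{v(\theta)}$ does not move it, and at least one such cell is needed. Thus the sequence has at least $1+|u|$ cells. Different edges $\epsilon$ give disjoint sets of cells, and the result follows by summing.
\end{proof}

\subsection{The upper bound without hubs}
For the rest of this section, assume that $\Cost_M\preceq f$.

\begin{lem}\label{lem:quad}
Let $u\lambda_2u'^{-1}\lambda_1^{-1}$ be a loop in $\wt S$. Suppose that each $\lambda_i$ is a reduced path of length at most $n$ in a left or right tree, and that $|u|+|u'|\le\ell$, where $\ell\ge1$. Then the loop has area at most $Cn\ell+f(C\ell)$.
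\end{lem}
\begin{proof}
The paths $\lambda_1,\lambda_2$ project to geodesics in $\cT$, and each has at most $\ell$ edges outside their common segment. If this segment has length at most $\ell$, then the loop has length at most $5\ell$ and area $\lesssim\ell^2$.

Otherwise the two geodesics traverse the common segment in the same direction. Join $\lambda_1$ to $\lambda_2$ by a path of the form $a^s$ in each flat of the segment. By~\eqref{eq:flat}, the first and last of these paths have length $\lesssim\ell$. They cut off two loops of area $\lesssim\ell^2$. What remains is a ladder of at most $n$ relations of the form~\eqref{eq:step}.

If both trees are left, or both are right, then $s$ is constant along the ladder, and its area is $\lesssim n\ell$. If one is left and one is right, then by Lemma~\ref{lem:trees}(1) the ladder follows a geodesic $[c,c']\subset\cC$ with $|c|,|c'|\lesssim\ell$. Its area is $\lesssim\cost(c)+\cost(c')\le f(C\ell)$.
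\end{proof}

\begin{lem}\label{lem:geod}
A geodesic in $X$ or $X_0$ does not cross the same wall twice in succession. The image in $P$ of a geodesic in $X$ does not run along five consecutive edges of a face.
\end{lem}
\begin{proof}
Suppose a geodesic contains a subpath $\rho p\rho'$, where $\rho,\rho'$ are rungs of one wall and $p$ lies in a sector. The ends of this subpath lie on the same side of the wall. The map to $\wt M$ induced by $K\to M$ does not increase length and is an isomorphism on that side. So the ends are joined by a path of length at most $|p|$, a contradiction.

For the second claim, consider the involution of $K^{(1)}$ which exchanges $S_i^{(1)}$ with $S_{1-i}^{(1)}$ and acts by
\[
a_j\mapsto a_j^{-1},\qquad\theta\mapsto\theta',\qquad\theta'\mapsto\theta,\qquad r_i\mapsto r_{-i}^{-1}.
\]
It takes every defining relation to a consequence of the relations, so it lifts to automorphisms of $X^{(1)}$. Combine it with the cyclic symmetry of $K$. For any lift of the hub and any two opposite walls meeting it, we obtain an automorphism $\sigma$ of $X^{(1)}$ which reflects the boundary of that hub and reverses its rungs in the two walls. Since $\sigma$ exchanges $\theta$ with $\theta'$, it reverses every rung of these two walls.

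If a geodesic ran along five consecutive edges of a face, it would contain a subpath $\rho p\rho'$ with $\rho,\rho'$ rungs in opposite walls. Then $\sigma(p)$ would join the ends of this subpath and would be shorter by two.
\end{proof}

\begin{prop}\label{prop:nohub}
We have $\delta_{K_0}\preceq f$.
\end{prop}
\begin{proof}
Take a geodesic triangle in $X_0$ of perimeter at most $n$. By Lemma~\ref{lem:geod} its sides project to geodesics in the tree of sectors. They form a possibly degenerate tripod with at most $n$ edges, and each corresponding wall is crossed exactly twice. In each such wall, join the two rungs by a geodesic strip of squares. The map to $\wt M$ shows that the strip has length at most $n$. So the strips have total area at most $n^2$.

Cutting along the strips leaves one loop in each sector of the tripod. The loops at the centre and at the three tips have length $\lesssim n$, hence area $\lesssim n^2$. The loop at any other vertex $v$ is as in Lemma~\ref{lem:quad}, where $u,u'$ are subpaths of the triangle of total length $\ell_v$. Since $\sum_v(\ell_v+1)\lesssim n$, these loops have total area at most
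\[
\sum_v\big(Cn(\ell_v+1)+f(C(\ell_v+1))\big)\le f(C'n)
\]
for some constant $C'$. Now apply Lemma~\ref{lem:dyadic}.
\end{proof}

\subsection{The upper bound with hubs}
Let $w$ be a geodesic triangle in $X$. Choose a van Kampen diagram $E$ of least area for its image $\bar w$ in $P$. \emph{Mark} the vertices of $E$, at most three, at which the sides of the triangle meet. Call a vertex of $E$ \emph{exposed} if it is unmarked and its link is a single edge. The unique corner at such a vertex is also called exposed.

\begin{lem}\label{lem:exposed}
Every face of $E$ has an exposed corner.
\end{lem}
\begin{proof}
Assign the angle $\pi$ to exposed corners, the angle $0$ to corners at vertices that are marked or have disconnected link, and the angle $\pi/2$ to all other corners. Put
\[
\kappa(v)=2\pi-\pi\chi(\operatorname{Lk}v)-\sum(\text{angles at }v),\qquad
\kappa(\Pi)=2\pi-\sum_{\text{corners of }\Pi}(\pi-\text{angle}).
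\]
By the combinatorial Gauss--Bonnet theorem~\cite{MW}, the curvatures of all vertices and faces add up to $2\pi$.

We may assume that $E$ has a face. Then a marked vertex has $\kappa\le\pi$. An unmarked vertex has $\kappa\le0$. Indeed, an interior vertex has at least four corners, by minimality of $E$ and Proposition~\ref{prop:P}. A vertex with disconnected link has $\chi(\operatorname{Lk}v)\ge2$. The link of an unmarked vertex is not a point, since the sides of $\bar w$ do not backtrack. In the remaining case the link is an arc, and the angles add up to at least $\pi$.

Next we show that $\kappa(\Pi)\le0$ for every face. A corner of angle $\pi/2$ is adjacent to an interior edge of $E$, so one of its two neighbouring corners in $\Pi$ is not exposed. If $\kappa(\Pi)>0$, the non-exposed corners of $\Pi$ are either at most three corners of angle $\pi/2$, or one corner of angle $0$ and at most one of angle $\pi/2$. In either case they are consecutive. So $\Pi$ has five consecutive exposed corners, and one side of $\bar w$ runs along six consecutive edges of $\Pi$. This contradicts Lemma~\ref{lem:geod}.

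A face with no exposed corner would have $\kappa\le2\pi-8\cdot\pi/2=-2\pi$. The total curvature would then be at most $3\pi-2\pi$, which is impossible.
\end{proof}

\begin{prop}\label{prop:upper}
If $\Cost_M\preceq f$, then $\delta_K\preceq f$.
\end{prop}
\begin{proof}
Let $w$ and $E$ be as above, with $|w|\le n$. Choose an exposed corner in each face of $E$, and index the faces by $i$. The $i$-th corner corresponds to a lift $\Pi_i$ of the hub and to a subpath $\gamma_i$ of $w$. This subpath lies in a sector, between two rungs of $w$, and joins the left and right trees through the corner of $\Pi_i$, in some order. Different faces give different subpaths. So the lengths $\ell_i=|\gamma_i|$ satisfy $\sum_i(\ell_i+1)\le n$.

By Lemma~\ref{lem:trees}(2) there is a configuration $c_i$ with $|c_i|\lesssim\ell_i$, and a path $\beta_i$ in the sector, of length at most $\ell_i$, from the start of $\gamma_i$ to $R_{c_i}(\Pi_i)$. At the start of $\gamma_i$, insert into $w$ the loop which follows $\beta_i$, goes once round $R_{c_i}(\Pi_i)$, and returns along $\beta_i$. Choose the direction so that the inserted loop cancels the boundary of the $i$-th face. Doing this for all $i$ produces a loop $w'$ of length $\lesssim n$. By~\eqref{eq:disc} and superadditivity,
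\[
\Area(w)\le\Area(w')+\sum_if(C(\ell_i+1))\le\Area(w')+f(Cn).
\]

Delete from $E$ each open face, together with its chosen exposed vertex and the two edges at that vertex. These deletions are collapses, so what remains is a tree. After backtracks are cancelled, the image of $w'$ in $P$ factors through this tree. Hence it is null-homotopic in the graph $P^{(1)}$.

The preimage of $K_0$ in $X$ is a graph of simply connected spaces over $P^{(1)}$, so $w'$ is null-homotopic in that preimage. Proposition~\ref{prop:nohub} gives $\Area(w')\le f(Cn)$. Thus geodesic triangles in $X$ satisfy the hypothesis of Lemma~\ref{lem:dyadic}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem A]
Let $A=A_{10}$, and let $f$ be admissible. Proposition~\ref{prop:machine} below gives an arboreal machine $M$ with ten counters and $\Cost_M\simeq f$. The group $G_M$ embeds in $A$ by Proposition~\ref{prop:embed}, and has a finite classifying space by Proposition~\ref{prop:P}. Its Dehn function is $\simeq f$ by Propositions~\ref{prop:lower} and~\ref{prop:upper}.
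\end{proof}

\begin{proof}[Proof of Corollary A]
For (1), take $f(n)=n^\alpha$ and $\varphi(m)=\lfloor\alpha_mm\rfloor$. Here $\alpha_m$ is an approximation to $\alpha$ within $1/(m+1)$, which requires only $O(\log m)$ digits.

For the other parts, let $\psi\ge0$ be a non-decreasing integer-valued function for which the relation $\psi(m)\le b$ is decidable in polynomial time. Then $f(n)=n^22^{\psi(\lfloor\log n\rfloor)}$ is admissible. The functions in (2) are obtained, up to $\simeq$, by taking $\psi(m)$ to be
\[
\lfloor\log\log(m+2)\rfloor,\qquad
\lfloor(\alpha-2)m\rfloor+\lfloor\beta\log(m+1)\rfloor,\qquad
m^2,\qquad 2^{\lfloor\gamma m\rfloor},
\]
or an iterated exponential of $m$.

For (3), take a Turing machine which on input $m$ writes $\max_{n<2^{m+1}}h(n)$ in unary. Let $\tau(m)$ be the sum of its running times on the inputs $0,\dots,m$, and put $\psi(m)=2^{\tau(m)}$. The relation $\psi(m)\le b$ is decided by simulating $\lfloor\log b\rfloor$ steps, and $f\ge h$.

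The last sentence of the corollary holds because every RAAG embeds in some $SL(d,\Z)$~\cite{DJ} and in some mapping class group~\cite{Kob}.
\end{proof}

For Theorem B we use the following result~\cite[Th.~1.3]{SBR}. Given a Turing machine, let $T(n)$ be the least number such that every accepted word of length at most $n$ is accepted within $T(n)$ steps. \emph{If $T^4$ is superadditive, then it is equivalent to the Dehn function of a finitely presented group.}

\begin{proof}[Proof of Theorem B]
Put $B(n)=2^{2^{n^4}}$, $n_1=2$ and $n_{i+1}=2^{B(n_i)}$. Let $N_1,N_2,\dots$ be a standard list of Turing machines in which each machine appears infinitely often. Let $L$ be the set of those $n_i$ for which $N_i$ does not accept $1^{n_i}$ within $B(n_i)$ steps. There is a procedure deciding whether $r\in L\cup\{0\}$ whose running time $\tau_r$ satisfies $B(r)\le\tau_r\lesssim2^{B(r)}$; the lower bound is arranged by idling.

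Consider a machine which accepts exactly the non-empty words $1^r0^p$ with $r\in L\cup\{0\}$, and does so by running this procedure $d^p$ times. It counts the repetitions in base $d$ on a separate tape. Its running time on such a word lies between $d^p\tau_r$ and $Cd^p\tau_r$, where $C$ does not depend on $d$. For $d\ge2C$, appending a $0$ at least doubles the running time, so $T(n+1)\ge2T(n)$.

Hence $f=T^4$ is superadditive, and $f(n)/n^2$ is non-decreasing. It is recursive, and it is equivalent to a Dehn function by the result just quoted. If $n_i\in L$, then $T(n_i)\ge B(n_i)$. If $n_i\notin L$, then $T(n)\lesssim d^nn_i$ for all $n<n_{i+1}$.

Suppose that $f\simeq\delta$, where $\delta$ is the Dehn function of a finitely presented subgroup $H$ of a RAAG. The two estimates on $T$ show that, for all large $i$,
\[
n_i\in L\iff\delta(n_i^2)>2^{n_i^3}.
\]
The word problem in $H$ is solvable in polynomial time. A word of length at most $n^2$ and area at most $y$ is freely equal to a product of at most $y$ conjugates of relators, with conjugators of length $\lesssim n^2+y$. So exhaustive search decides the inequality $\delta(n^2)>2^{n^3}$ in time $2^{2^{O(n^3)}}$. This is less than $B(n)$ for large $n$. The machine performing the search is $N_i$ for arbitrarily large $i$, which contradicts the definition of $L$.
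\end{proof}

\section{Machines with prescribed cost}\label{sec:machine}

It remains to prove the following.

\begin{prop}\label{prop:machine}
For each admissible $f$ there is an arboreal machine $M$ with ten counters and $\Cost_M\simeq f$.
\end{prop}

The cost must be controlled for all configurations, including those that never arise in an intended computation. We therefore assemble $M$ from pieces which finish in linear time from every configuration.

\subsection{Routines}
\begin{defi}(Routine)
A \emph{routine} is a machine with a start state and some output states, from which no edges issue, such that:
\begin{enumerate}
\item[(R1)] the configuration graph is a forest, and each component contains exactly one configuration whose state is an output state;
\item[(R2)] the geodesic from any configuration $(q,s)$ to this output configuration has length $\lesssim1+\sum_j|s_j|$, the sum being over the counters that the routine tests or shifts.
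\end{enumerate}
\end{defi}

We \emph{run} a routine by following this geodesic, and we call its length the \emph{time} taken. Shifts are bounded, so a run from a configuration of size $n$ stays among configurations of size $\lesssim1+n$. Its total weight is therefore $\lesssim(1+n)^2$.

A \emph{program} is made from finitely many routines. Each of their output states is either declared an output of the program, or joined to the start state of one of the routines by an edge with empty test and any shift.

In the configuration graph of a program, contract each component coming from a constituent routine. Every vertex of the resulting graph has at most one outgoing edge, so any cycle in it is directed. If execution ends from every configuration, it follows that (R1) holds, and that the geodesic to the output is the concatenation of the successive runs. In particular, a program whose flow chart has no cycles is a routine.

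\begin{lem}\label{lem:instr}
With three extra scratch counters, each of the following \emph{instructions} is performed by a routine:
\begin{enumerate}
\item replace a counter by an integral affine function of the counters;
\item replace a counter $x$ by $\lfloor x/d\rfloor$, for a constant $d\ge1$, and branch on the remainder;
\item branch on whether an integral affine function of the counters is $\ge0$.
\end{enumerate}
The routine involves only the scratch counters and the counters named in the instruction. When run from its start state, it works for any initial scratch values and leaves the scratch counters at zero.
\end{lem}
\begin{proof}
Fix a counter $x$ and a vector $w$ with $x$-coordinate zero. Take a directed cycle of states $p_0,\dots,p_{d-1}$ in which every edge subtracts $1$ from $x$, and the edge entering $p_0$ also adds $w$. Join each $p_r$ to its own output state by an edge testing $x=0$. The configurations over the cycle form disjoint lines, each with exactly one vertex where $x=0$. So this is a routine. Started at $p_0$, it adds $\lfloor x/d\rfloor w$ to the counters, sets $x$ to zero, and exits according to $x\bmod d$. This holds for negative $x$ too, when the line is followed backwards.

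In this way we can erase a counter, or empty it while adding fixed multiples of it to other counters. For (1), erase two scratch counters. Empty each argument in turn into both, with the required coefficient in the first and coefficient $1$ in the second, and restore it from the second. Add the constant term by a shift. Then erase the target and empty the first scratch counter into it. For (2), erase a scratch counter, divide $x$ into it, and empty it back.

For (3), call the scratch counters $x,y,\eta$. By (1) we may put the affine function in $x$, so it suffices to find the sign of $x$. Let $H$ be the routine $x:=\lfloor x/2\rfloor$ just described, which uses only $x$ and $y$. Join its outputs to its start state $p$ by edges that add $1$ to $\eta$. Since $\eta$ increases, the contracted graph has no directed cycle. So the configuration graph is a forest.

Repeated runs of $H$ lead from any configuration to the state $p$ with $y=0$ and $x\in\{0,-1\}$. The values of $x$ decrease geometrically, so this takes time $\lesssim1+|x|+|y|$. From then on a run of $H$ takes bounded time and changes only $\eta$. Hence, for fixed values of the other counters, there are exactly two components. Each contains exactly one of the configurations with state $p$ and $(x,y,\eta)=(0,0,0)$ or $(-1,0,0)$. That configuration is reached, by moving forwards or backwards in $\eta$, in total time $\lesssim1+|x|+|y|+|\eta|$.

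Join $p$ to one output state by an edge testing $x=y=\eta=0$. Join it to a second output state by an edge adding $1$ to $x$, followed by an edge with the same test. The result is a routine. Started at $p$, it takes the first exit exactly when $x\ge0$.

Finally, end each instruction by erasing all three scratch counters.
\end{proof}

\subsection{Deciding when to stop}
Besides the scratch counters we use seven counters $z,t,u,m,b,w_1,w_2$. We need two routines that contain loops.

The first is ``while $u\ge2$, put $u:=\lfloor u/2\rfloor$ and add a fixed constant to $m$ or $b$'', where the addition is a shift on a connecting edge. From any configuration, after boundedly many instructions the scratch counters are zero. Each later pass takes time $\lesssim1+|u|$, and $u$ halves. So this is a routine. It computes integer parts of logarithms.

For the second, take a one-tape Turing machine deciding $\varphi(m)\le b$ in polynomial time. Store the two halves of its tape in $w_1,w_2$, as integers in a suitable base, so that each step is a bounded number of instructions. Write its input by repeatedly halving $m$ and $b$. This gives a program $D$ on $m,b,w_1,w_2$. Started with $m,b\ge0$ and $w_1=w_2=0$, it decides whether $\varphi(m)\le b$ using at most
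\[
N=(\log(m+b+4))^{O(1)}
\]
instructions, and its counters stay bounded by $2^{O(N)}$.

Let $D^*$ be obtained by inserting the following \emph{guard} before each instruction of $D$:
\begin{quote}
if $u<1$, or if one of $|m|,|b|,|w_1|,|w_2|$ exceeds $u$, exit with the answer ``no''; otherwise put $u:=\lfloor u/2\rfloor$.
\end{quote}
From any configuration, boundedly many instructions take us to an exit or through a complete guard. After a complete guard is passed with the value $u$, the next instruction and the next guard take time $\lesssim u$. As $u$ halves each time, $D^*$ is a routine.

Suppose that $D^*$ is started with $w_1=w_2=0$, $m,b\ge0$ and $m+b\le4\log u$. Then the answer ``yes'' is always correct. Moreover $N=o(\log u)$, so there is a constant $u_0$ such that, if $u\ge u_0$, no guard causes an exit. In that case the answer ``no'' is correct too.

\subsection{The machine}
\begin{proof}[Proof of Proposition~\ref{prop:machine}]
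Consider the program that repeats the following \emph{round}.
\begin{enumerate}
\item If $z<1$ or $t<1$, stop.
\item Put $m:=\lfloor\log z\rfloor$ and $b:=\lfloor\log t\rfloor+2\lfloor\log(z+t)\rfloor$. Then put $w_1:=0$, $w_2:=0$ and $u:=z+t$.
\item Run $D^*$. If the answer is ``yes'', stop.
\item Erase all counters except $z$ and $t$, and add $1$ to $t$.
\end{enumerate}
A single round is a routine. After step (2) we have $m+b\le4\log u$ and
\begin{equation}\label{eq:b}
t(z+t)^2/8<2^b\le t(z+t)^2.
\end{equation}
Since $b\to\infty$ as $t\to\infty$, the program stops from every configuration. So it satisfies (R1).

Let all stops lead to a single output state $q_0$. For $1\le j\le10$, add a loop at $q_0$ with test $\{1,\dots,j-1\}$ and shift $\varepsilon_j$. These loops make $\{q_0\}\times\Z^{10}$ into a tree, in which the geodesic from $s$ to $0$ empties the counters one after another. Its weight is $\lesssim|s|^2$. The resulting machine $M$ is arboreal.

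\emph{Upper bound.} Start from any configuration of size at most $n$, where $n\ge1$. Finish the current round and perform one more. This has weight $\lesssim n^2$. If the program has stopped, the remaining cost is also $\lesssim n^2$.

Otherwise we are at step (1), with $1\le z,t\lesssim n$ and all other counters zero. The program now performs rounds for the values $t,t+1,\dots,t^*$, and stops. The round with value $t'$ has weight $\lesssim(z+t')^2$, and emptying the counters at the end has weight $\lesssim(z+t^*)^2$. If $t^*=t$, the total is $\lesssim n^2$.

If $t^*>t$, the round with value $t^*-1$ did not stop. So in that round either $z+t^*-1<u_0$ or $b<\varphi(m)$. In both cases~\eqref{eq:b} gives $t^*(z+t^*)^2\lesssim f(z)$, and this bounds the remaining cost. Hence $\Cost_M(n)\le f(Cn)$.

\emph{Lower bound.} Start at step (1) with $z=2^m$, $t=1$ and all other counters zero. Let $t^*$ be the value of $t$ in the last round. In that round $\varphi(m)\le b$, so $t^*(z+t^*)^2\gtrsim f(z)$ by~\eqref{eq:b}.

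In the round with value $t$, the counter $u$ goes from $0$ to $z+t$ by bounded shifts. So this round has weight $\gtrsim(z+t)^2$. Therefore
\[
\Cost_M(2^m+1)\gtrsim\sum_{t=1}^{t^*}(z+t)^2\gtrsim t^*(z+t^*)^2\gtrsim f(2^m).
\]
As $f$ is non-decreasing, $f\preceq\Cost_M$.
\end{proof}

\section{Open questions}\label{sec:open}

The exponents in Corollary~A form a smaller class than those that Olshanskii~\cite{Ols} realizes in arbitrary finitely presented groups.

\begin{que}
If $n^\alpha$ is the Dehn function of a finitely presented group, is it the Dehn function of a finitely presented subgroup of a RAAG?
\end{que}

The only property of RAAGs used in Theorem~B is that their word problem can be solved quickly. We do not know whether there is any other obstruction.

\begin{que}
Let $G$ be a finitely presented group whose word problem is solvable in polynomial time. Is its Dehn function equivalent to that of a finitely presented subgroup of a RAAG?
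\end{que}

\end{document}
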